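# The KP-I equation is globally well-posed in $L^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the KP-I equation is globally well-posed for arbitrary real $L^2$ data on the plane, on both cylinders, and on every rectangular torus. The flow preserves each space in the scale between $L^2$ and the energy space, with bounds uniform in time. In particular, KP-I is unconditionally globally well-posed in the energy space of the torus. On $\mathbb R\times\mathbb T$ we show that the $L^2$ result is sharp.

## 1. Introduction

We study real solutions of the KP-I equation
$$\big(u_t+u_{xxx}+3(u^2)_x\big)_x=3u_{yy} \tag{1}$$
on $M=M_1\times M_2$, where each factor is $\mathbb R$ or a circle $\mathbb T$ of arbitrary length. The equation formally conserves the $L^2$ norm and the energy
$$\mathcal E(u)=\int_M \tfrac12u_x^2+\tfrac32(\partial_x^{-1}u_y)^2-u^3 .$$

### Previous results

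Bourgain [2] proved in 1993 that KP-II is globally well-posed in $L^2$. For KP-I, Picard iteration fails in the anisotropic Sobolev spaces [16], and the flow is not uniformly continuous on bounded sets of the energy space [14]. Colliander, Kenig and Staffilani [3] recovered an iteration for small data in weighted spaces with two derivatives. Global well-posedness for large regular data was proved in [17, 9, 7].

Write $H^{s,0}$ for the space with $s$ derivatives in $x$ in $L^2$. The best previous results known to us are the following.

- **On $\mathbb R^2$.** Ionescu, Kenig and Tataru [8] proved global well-posedness in the energy space. Guo [5] and Kinoshita, Sanwal and Schippa [12] proved local well-posedness in $H^{s,0}$ for $s>1/2$. Guo and Molinet [6] proved unconditional uniqueness for $s>3/4$. The $L^2$ problem is stated as open in [5].
- **On $\mathbb R\times\mathbb T$.** Robert [19] proved global well-posedness in the energy space.
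- **On $\mathbb T^2$.** Ionescu and Kenig [7] proved global well-posedness in the second energy space. Zhang [23] proved local well-posedness in a Besov space strictly contained in the energy space. The energy-space problem is stated as open in [19].

### New results

Write $\zeta=(\xi,\eta)$ for the frequency, and for $\xi\ne0$ put
$$\theta=\eta/\xi,\qquad \lambda=(\xi^2+3\theta^2)^{1/2}.$$
Let $\mathcal H=L^2(M;\mathbb R)$ if $M_1=\mathbb R$. If $M_1$ is a circle, let $\mathcal H$ be the subspace defined by the usual constraint $\int u\,dx=0$. Let $E^s\subset\mathcal H$ have the norm $\|(1+\lambda^2)^{s/2}\hat u\|_{L^2}$. Thus $E^0=\mathcal H$, and $E^1$ is the energy space. A *solution* on an interval $I$ is a function $u\in C(I;\mathcal H)$ satisfying (1) in distributions.

**Theorem 1.** *For each such $M$ there is a jointly continuous one-parameter group $\Phi:\mathbb R\times\mathcal H\to\mathcal H$ with the following properties.*

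*(a) For every $u_0\in\mathcal H$, the curve $\Phi(t)u_0$ is a global solution with constant $L^2$ norm.*

*(b) If $0\in I$, every solution $u\in C(I;\mathcal H)\cap L^2_{\rm loc}(I;L^4(M))$ equals $\Phi(t)u(0)$.*

*(c) For $0\le s\le1$, $\Phi$ restricts to a continuous map $\mathbb R\times E^s\to E^s$, and*
$$\sup_{t\in\mathbb R}\|\Phi(t)u_0\|_{E^s}\le C\big(M,s,\|u_0\|_{E^s}\big).$$
*For $s=1$ the energy is conserved.*

Since $E^s\subset L^4$ for $s>3/4$, KP-I is unconditionally globally well-posed in $E^s$ for $3/4<s\le1$. For $L^2$ data, uniqueness has the meaning usual in [10]: $\Phi$ is the only continuous extension of the flow on regular data.

**Theorem 2.** *Let $M=\mathbb R\times\mathbb T$ and $q(x)=2\operatorname{sech}^2x$. There are smooth data $u_n$, bounded in $L^2$, such that for all $t\in\mathbb R$ and $s<0$,*
$$\Phi(t)u_n\to q(x-7t)\quad\text{in }H^{s,0},\qquad\text{whereas}\quad \Phi(t)q=q(x-4t).$$
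*Hence, for $t\neq0$, the map $\Phi(t)$ has no continuous extension to any $H^{s,0}$ with $s<0$.*

We do not claim sharpness on the other domains, uniqueness in all of $C(I;L^2)$, or persistence of $H^{s,0}$ regularity.

### Method

We use the method of commuting flows of Killip and Vişan [10]. As noted in [12], it had not been extended to the KP equations. The algebra is classical: the Lax operator $i\partial_y+\partial_x^2+u$ [4], Riccati generating functions [15], the KP conservation laws [22], and squared eigenfunction symmetries [18].

The main new step is Proposition 5. It shows that the squared eigenfunction is an analytic function of $u\in L^2$ that gains one full $x$-derivative. The associated flows are therefore ordinary differential equations in $L^2$. In Section 5 we show that they converge to the KP-I flow. No earlier well-posedness theorem is used.

### Notation

By the scaling $u\mapsto\mu^2u(\mu^3t,\mu x,\mu^2y)$ we assume that all periods are at least $1$. Put $\hat f(\zeta)=\int_M fe^{-i(x\xi+y\eta)}$, and give the dual group its Plancherel measure. In either frequency variable, an interval of length $r\ge1$ then has measure $O(r)$, uniformly in the periods.

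We write $\|\cdot\|$ for the $L^2$ norm, $\|\cdot\|_p$ for the $L^p$ norm, $\langle\xi\rangle=1+|\xi|$, and $\langle f,g\rangle=\int fg$, without conjugation. The transpose of a Fourier multiplier $m(\zeta)$ is $m^\top(\zeta)=m(-\zeta)$.

For $R\ge1$, let $P_R$ be the Fourier projection onto
$$\Omega_R=\{\xi\ne0,\ \lambda\le R\}\subset[-R,R]\times[-R^2,R^2].$$
This set has measure $O(R^3)$. Define the KP-I vector field by
$$\widehat{V(u)}=i\xi\big(\lambda^2\hat u-3\widehat{u^2}\big)\qquad(\xi\ne0).$$
The map $P_RV:\mathcal H\to\mathcal H$ is continuous. Integrating (1) in time and taking Fourier transforms shows that $u\in C(I;\mathcal H)$ is a solution if and only if
$$\partial_tP_Ru=P_RV(u)\qquad\text{for every }R. \tag{2}$$

## 2. The Riccati equation for regular potentials

For $\kappa\ge1$ let $D=i\partial_y+\partial_x^2+2\kappa\partial_x$. Define multipliers
$$S=\frac1{2\kappa+i(\theta+\xi)},\qquad S^\top=\frac1{2\kappa+i(\theta-\xi)},\qquad T=2\kappa S,$$
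all set to zero at $\xi=0$. Then
$$SD=\partial_x,\qquad S^\top D^\top=-\partial_x,\qquad |T|\le1. \tag{3}$$
As $\kappa\to\infty$, $T$ and $T^\top$ tend to $1$ uniformly on each $\Omega_R$.

Let $\mathcal A$ be the algebra $H^6(M;\mathbb C)$. Define $w$, $\rho=\rho_\kappa(u)$ and $\beta=\beta_\kappa(u)$ by
$$w=-S(u+w^2),\qquad \rho=-2S^\top\big(w(1+\rho)\big),\qquad \beta=\int w^2. \tag{4}$$
If $u/\kappa^2$ is small in $\mathcal A$, the contraction principle gives a unique solution with $w/\kappa$ and $\rho$ small in $\mathcal A$. It is holomorphic in $u$. Denote the Taylor term of degree $n$ by a superscript $[n]$. Cauchy's estimates give, with $C$ independent of $\kappa$,
$$\|\rho_\kappa^{[n]}(u)\|_{\mathcal A}\le\big(C\kappa^{-2}\|u\|_{\mathcal A}\big)^n. \tag{5}$$
Iterating (4) gives the first nonzero terms:
$$\begin{aligned}
4\kappa^2\beta^{[2]}&=\langle u,T^\top Tu\rangle,&\quad 2\kappa^2\rho^{[1]}&=T^\top Tu,\\
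8\kappa^4\beta^{[3]}&=\langle T^\top Tu,(Tu)^2\rangle,&\quad 8\kappa^4\rho^{[2]}&=T^\top T\big((Tu)^2\big)+2T^\top\big(Tu\cdot T^\top Tu\big).
\end{aligned} \tag{6}$$

**Lemma 3.** *Fix $\kappa,\varkappa\ge1$ and let $u$ be sufficiently small in $\mathcal A$. Then $\beta_\kappa'(u)f=\langle\rho_\kappa(u),f\rangle$. If $u$ is real, then*
$$\langle\operatorname{Re}\rho_\kappa(u),\,\partial_x\operatorname{Re}\rho_\varkappa(u)\rangle=0 .$$

*Proof.* The derivative $\dot w$ in the direction $f$ satisfies $\dot w=-S(f+2w\dot w)$. By (4),
$$\langle\rho,f+2w\dot w\rangle=2\langle w(1+\rho),\dot w\rangle .$$
Hence $\langle\rho,f\rangle=2\langle w,\dot w\rangle$, which is the first claim.

The second claim is trivial when $\kappa=\varkappa$, so assume $\kappa\ne\varkappa$. For real $k$, call $(p,r)$ a *$k$-pair* if $p-k$ and $r-1$ are small in $H^5$ and
$$ip_y+(p_x+p^2+u)_x=0,\qquad ir_y+(2pr-r_x)_x=0. \tag{7}$$
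By (3) and (4), $(\kappa+w,1+\rho_\kappa)$ is a $\kappa$-pair.

Given a $k$-pair, set $\tilde p=r_x/r-p$. The second equation in (7) gives
$$\tilde p_x+\tilde p^2=p_x+p^2+i(\log r)_y,$$
and $2\tilde pr-r_x=-(2pr-r_x)$. So $(\tilde p,r)$ satisfies (7) with $i$ replaced by $-i$. Since $u$ is real, $(\bar{\tilde p},\bar r)$ is a $(-k)$-pair.

It therefore suffices to prove $\langle r_1-1,\partial_xr_2\rangle=0$ whenever $(p_1,r_1)$ and $(p_2,r_2)$ are pairs with $k_1\ne k_2$. Indeed, we can then take $k_1=\kappa$ and $k_2=\pm\varkappa$. Put
$$d=p_1-p_2,\qquad e=d_x+p_1^2-p_2^2,\qquad j_l=(p_1+p_2)r_l-\partial_xr_l\quad(l=1,2).$$
The first equation in (7) gives $id_y+e_x=0$, so the operators $\partial_x+d$ and $i\partial_y-e$ commute. The second gives
$$(i\partial_y-e)r_2+(\partial_x+d)j_2=0,\qquad (i\partial_y+e)r_1+(\partial_x-d)j_1=0. \tag{8}$$

Since $d$ is close to the nonzero real constant $k_1-k_2$, a Neumann series yields $f\in\mathbb C+H^5$ with $(\partial_x+d)f=r_2$. By (8), the bounded function $(i\partial_y-e)f+j_2$ is annihilated by $\partial_x+d$. It must vanish, because $\operatorname{Re}d$ has a fixed sign and is bounded away from zero. The second identity in (8) now gives
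$$i(fr_1)_y+(fj_1)_x=r_2j_1-r_1j_2=r_1\partial_xr_2-r_2\partial_xr_1 .$$

Subtracting constants inside the derivatives, we see that the integrable function
$$(r_1-1)\partial_xr_2-(r_2-1)\partial_xr_1$$
is the divergence of an $L^2$ vector field. Its integral is therefore zero. To see this, test against dilated cutoffs in the noncompact variables. In dimension at most two their gradients are bounded in $L^2$, and the supports of the gradients escape to infinity. An integration by parts finishes the proof. ∎

## 3. A bilinear estimate

Put $\Lambda(\zeta)=1+|\eta+\xi^2|/\langle\xi\rangle$ and
$$\|h\|_X=\|\langle\xi\rangle\Lambda^{3/4}\hat h\|,\qquad \|g\|_Y=\|\Lambda^{1/4}\hat g\|,\qquad \|F\|_Z=\|\Lambda^{-1/4}\hat F\|.$$
These are restriction norms for the Schrödinger equation with $y$ as time. The next lemma is a counting argument in the style of Bourgain [1].

**Lemma 4.** *Uniformly over all periods at least $1$, we have $\|h\bar g\|\lesssim\|h\|_X\|g\|_Y$. Consequently,*
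$$\|fh\|_Z\lesssim\|f\|\,\|h\|_X,\qquad \|h\|_4\lesssim\|h\|_X,\qquad \|h\bar g\|_{H^{1,0}}\lesssim\|h\|_X\|g\|_X. \tag{9}$$

*Proof.* Let $N,L,K\ge1$ be dyadic. Suppose that $\hat h$ is supported where $\langle\xi\rangle\sim N$ and $\Lambda\sim L$, and that $\hat g$ is supported where $\Lambda\sim K$. The support of $\hat h$ has measure $O(N^2L)$, so
$$\|h\bar g\|\le\|h\|_\infty\|g\|\lesssim NL^{1/2}\|h\|\|g\|. \tag{10}$$
We claim that also
$$\|h\bar g\|\lesssim N^{3/4}LK^{1/2}\|h\|\|g\|. \tag{11}$$

Write $\widehat{h\bar g}(\zeta)=\int\hat h(\zeta')\overline{\hat g(\zeta'-\zeta)}\,d\zeta'$, and first consider $|\xi|\ge N^{1/2}$. On the support of the integrand,
$$|\eta'+\xi'^2|\lesssim NL,\qquad |\eta'-\eta+(\xi'-\xi)^2|\lesssim K(N+|\xi|).$$
Subtracting gives $|2\xi\xi'+\eta-\xi^2|\lesssim NL+K(N+|\xi|)$. So $\xi'$ lies in an interval of length $O(N^{1/2}(L+K))$. For each $\xi'$, the variable $\eta'$ lies in an interval of length $O(NL)$. The support thus has measure $O(N^{3/2}L^2K)$, and Cauchy–Schwarz gives (11) for this part.

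For $|\xi|<N^{1/2}$, split $h$ and $g$ into pieces whose $x$-frequencies lie in consecutive intervals of length $N^{1/2}$. Only equal or adjacent intervals interact. Each piece $h_J$ satisfies $\|h_J\|_\infty\lesssim N^{3/4}L^{1/2}\|h_J\|$. Summing by Cauchy–Schwarz completes the proof of (11).

The geometric mean of (10) and (11), with weights $3/4$ and $1/4$, has constant $N^{15/16}L^{5/8}K^{1/8}$. This is summable against $N^{-1}L^{-3/4}K^{-1/4}$, which proves the main estimate.

The first bound in (9) follows by duality, and the second by taking $g=h$. The third follows from the product rule and $\|g\|_Y+\|g_x\|_Y\lesssim\|g\|_X$. ∎

## 4. The squared eigenfunction for $L^2$ potentials

Define
$$b_\kappa(u)=\|(1-P_\kappa)u\|+\kappa^{-3/4}\|\widehat{P_\kappa u}\|_{4/3}.$$
By Hölder's inequality, $b_\kappa(u)\lesssim\|u\|$.

**Proposition 5.** *There is an absolute $\delta\in(0,1)$ such that, for every $\kappa\ge1$, the Taylor series of $\beta_\kappa$ and $\rho_\kappa$ extend to bounded holomorphic maps*
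$$\{u\in L^2(M;\mathbb C):\|u\|<\delta\kappa^{1/2}\}\longrightarrow\mathbb C\ \text{ and }\ H^{1,0},$$
*respectively. For $\|u\|\le\frac12\delta\kappa^{1/2}$, their Taylor tails satisfy*
$$\big\|\widehat{\rho_\kappa^{[\ge3]}(u)}\big\|_{L^\infty(\Omega_\kappa)}\lesssim\kappa^{-9/2}\|u\|^3, \tag{12}$$
$$\big|\beta_\kappa^{[\ge n]}(u)\big|\lesssim\kappa^{-1-n/2}\|u\|^{n-2}\,b_\kappa(u)^2\qquad(n=3,4). \tag{13}$$

The idea is as follows. Formally $w=\mu_x/\mu$, where $(D+u)\mu=0$. Solving directly for $\mu$ is obstructed by the singularity of $D^{-1}$ at zero frequency. Solving for $w$ amounts to dividing by $\mu$, on which we have no pointwise control. So we write $\mu=e^{\phi}(1+h)$, with $\phi$ of low frequency and $h$ of high frequency. We then express $\beta$ and $\rho$ using only $v=\phi_x$ and $h$, with no division.

*Proof.* We first take $\kappa=1$. All $L^2$-level constants below are uniform over periods at least $1$.

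**Step 1: a fixed point problem.** Let $\Pi$ be the Fourier projection onto $[-1,1]^2$, and let $\Pi^\perp=1-\Pi$. Outside this square,
$$|D(\zeta)|=|\eta+\xi^2-2i\xi|\gtrsim\langle\xi\rangle\Lambda,$$
so $D^{-1}\Pi^\perp:Z\to X$ is bounded. For $F\in Z$ set
$$q=\Pi F,\qquad v=Sq,\qquad h=D^{-1}\Pi^\perp F,\qquad [F]=\|\Pi^\perp F\|_Z+\|\widehat{\Pi F}\|_{4/3}.$$
By (9) and the Hausdorff–Young inequality,
$$\|q\|+\|v\|+[F]\lesssim\|F\|_Z,\qquad \|h\|_X+\|h\|_4+\|v\|_4+\|v\|_\infty+\|v_x\|_\infty\lesssim[F]. \tag{14}$$

Consider the equation
$$F=-u-\mathcal N,\qquad \mathcal N=(u+q+v^2)h+(2h_x+v)v. \tag{15}$$
By (9) and (14), $\mathcal N$ is a bounded polynomial map $L^2\times Z\to Z$ with only quadratic and cubic terms. For $\|u\|<\delta$, with $\delta$ small, the contraction principle gives a holomorphic solution $F(u)$ with $\|F\|_Z\le2\|u\|$. The same bounds and Hölder's inequality give
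$$\|\mathcal N\|_Z+\|\mathcal N\|_{4/3}\lesssim\|u\|\,[F].$$
Put $b(u)=\|\Pi^\perp u\|+\|\widehat{\Pi u}\|_{4/3}$. Then (15) gives $[F]\le b(u)+C\|u\|[F]$. Hence
$$[F]\lesssim b(u),\qquad \|\mathcal N\|_Z+\|\mathcal N\|_{4/3}\lesssim\|u\|\,b(u),\qquad \|\mathcal N\|_1\lesssim\|u\|^2, \tag{16}$$
where the last bound is Cauchy–Schwarz.

**Step 2: extension of $\beta$.** Suppose that $u$ is small in $\mathcal A$. The multipliers $D^{-1}\Pi^\perp$ and $\partial_xD^{-1}\Pi^\perp$ are bounded, so the iteration for (15) also converges in $\mathcal A$. Thus $q,v,h,h_x$ are small in $\mathcal A$.

Put $\nu=1+h$ and $c=u+q+v^2$. Since $F=q+Dh$, equation (15) says
$$\mathcal L\nu=0,\qquad \mathcal L=D+2v\partial_x+c.$$
Set $w=v+h_x/\nu$. Dividing by $\nu$ gives
$$q+D\log\nu+u+w^2=0 .$$
Applying $S$ shows that $w=-S(u+w^2)$, so this is the function $w$ in (4).

The last display and (15) also give $w^2=\mathcal N+D(h-\log(1+h))$. The final term integrates to zero, because $h-\log(1+h)\in W^{2,1}$. Moreover $\langle q,h\rangle=\langle v,h_x\rangle=0$, by the Fourier supports. Therefore
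$$\beta=\int uh+v^2+v^2h. \tag{17}$$
The right side is bounded and holomorphic on the $L^2$ ball $\|u\|<\delta$.

**Step 3: extension of $\rho$.** Still for $u$ small in $\mathcal A$, define
$$\nu^*=1+g=\frac{1+\rho}{\nu},\qquad m=w\nu=v+vh+h_x .$$
Then
$$\rho=h+g+hg,\qquad \rho=-2S^\top(m\nu^*). \tag{18}$$
Let $\mathcal L^\top f=D^\top f-2(vf)_x+cf$. The product rule, (3) and (18) give
$$\nu\,\mathcal L^\top\nu^*-\nu^*\mathcal L\nu=D^\top\rho-2(m\nu^*)_x=0.$$
So $\mathcal L^\top\nu^*=0$. We use this equation for $\Pi^\perp g$, and we use (18) together with $\Pi h=0$ for $\Pi g$. This yields
$$g=(D^\top)^{-1}\Pi^\perp\Big[2\big(v(1+g)\big)_x-c(1+g)\Big]-\Pi\Big[hg+2S^\top\big(m(1+g)\big)\Big]. \tag{19}$$

We now solve the linear equation (19) for every $u$ with $\|u\|<\delta$, taking $m=v+vh+h_x$. Let $\bar X$ and $\bar Z$ be the spaces of complex conjugates of elements of $X$ and $Z$. Their weights are obtained by the reflection $\zeta\mapsto-\zeta$, so $(D^\top)^{-1}\Pi^\perp:\bar Z\to\bar X$ is bounded. Also $\Pi$ and $\Pi S^\top$ map both $L^1$ and $L^2$ to $\bar X$. By (9) and (14),
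$$\|v_x\|+\|c\|+\|m\|\lesssim\|u\|,$$
$$\|(vg)_x\|+\|cg\|_{\bar Z}+\|hg\|_1+\|mg\|_1\lesssim\|u\|\,\|g\|_{\bar X}.$$
After decreasing $\delta$, equation (19) therefore has a unique solution $g\in\bar X$. It is holomorphic in $u$ and satisfies $\|g\|_{\bar X}\lesssim\|u\|$. Since $\mathcal A\subset\bar X$, it agrees with the earlier $g$ when $u$ is small in $\mathcal A$.

By the last estimate in (9), $h+g+hg$ is a bounded holomorphic extension of $\rho$ with values in $H^{1,0}$.

**Step 4: the tails.** By (19), $\Pi\rho=-2S^\top\Pi(v+vh+mg)$. Since $v=-S\Pi(u+\mathcal N)$ and $\rho^{[1]}=2S^\top Su$,
$$\Pi(\rho-\rho^{[1]})=2S^\top\Pi\,(S\mathcal N-vh-mg).$$
The functions $\mathcal N$, $vh$ and $mg$ are $O(\|u\|^2)$ in $L^1$. So the Fourier transform of this expression is $O(\|u\|^2)$ in $L^\infty$.

Next put $h_0=-D^{-1}\Pi^\perp u$ and $v_0=-S\Pi u$. By (15) and (17),
$$\beta-\langle u,h_0\rangle-\langle v_0,v_0\rangle=-\langle\Pi^\perp u,D^{-1}\Pi^\perp\mathcal N\rangle-\langle S^\top(v+v_0),\mathcal N\rangle+\int v^2h .$$
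Each term on the right is $O(\|u\|\,b(u)^2)$, by (14) and (16). For the second term we use $\|S^\top(v+v_0)\|_4\lesssim\|\hat v+\hat v_0\|_{4/3}\lesssim b(u)$. Since the right side is of cubic order, the left side equals $\beta-\beta^{[2]}$.

Apply these two bounds to $\tau u$ for complex $|\tau|<\delta/\|u\|$, and use Cauchy's estimates in $\tau$. For $\|u\|\le\delta/2$ we obtain
$$\big\|\widehat{\Pi\rho^{[\ge3]}}\big\|_\infty\lesssim\|u\|^3,\qquad |\beta^{[\ge n]}|\lesssim\|u\|^{n-2}b(u)^2\quad(n=3,4).$$

**Step 5: scaling.** For general $\kappa$ put $\tilde u(x,y)=\kappa^{-2}u(x/\kappa,y/\kappa^2)$. The periods do not decrease, and
$$\|\tilde u\|=\kappa^{-1/2}\|u\|,\qquad \beta_\kappa(u)=\kappa^{-1}\beta_1(\tilde u),\qquad \widehat{\rho_\kappa(u)}(\xi,\eta)=\kappa^{-3}\,\widehat{\rho_1(\tilde u)}(\xi/\kappa,\eta/\kappa^2).$$
The set $\Omega_\kappa$ is mapped into $[-1,1]^2$, and the $L^{4/3}$ norm of a Fourier transform is multiplied by $\kappa^{-5/4}$. Splitting $u=P_\kappa u+(1-P_\kappa)u$ therefore gives $b(\tilde u)\lesssim\kappa^{-1/2}b_\kappa(u)$. The proposition follows. ∎

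By analyticity along rays and the density of $\mathcal A$, Lemma 3 remains true on these $L^2$ balls. For the same reason, $\beta_\kappa$ is translation invariant, $\rho_\kappa$ commutes with translations, and $\rho_\kappa$ has zero $x$-mean when $x$ is periodic. The formulas (6) extend by continuity. For $\rho^{[2]}$ we read (6) as an identity of Fourier transforms, and for $\beta^{[3]}$ we use it only when $\hat u\in L^2\cap L^{4/3}$.

## 5. Construction of the flow

Fix $A\ge1$, and let $B=\{u\in\mathcal H:\|u\|<A\}$ and $\kappa_0=(2A/\delta)^2$. For $\kappa\ge\kappa_0$ and $u\in B$ define
$$\mathcal E_\kappa(u)=2\kappa^2\|u\|^2-8\kappa^4\operatorname{Re}\beta_\kappa(u),$$
$$\Gamma_\kappa=-8\kappa^4\operatorname{Re}\rho_\kappa,\qquad W_\kappa=\partial_x\Gamma_\kappa,\qquad V_\kappa(u)=4\kappa^2u_x+W_\kappa(u).$$

### The approximate flows

By Proposition 5, $W_\kappa:B\to\mathcal H$ is smooth, bounded and Lipschitz. Since $\Gamma_\kappa$ is a gradient, its derivative $\Gamma_\kappa'(u)$ is symmetric. Translation invariance of $\beta_\kappa$ and Lemma 3 give
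$$\langle u,W_\kappa(u)\rangle=0,\qquad \langle\Gamma_\kappa(u),W_\varkappa(u)\rangle=0. \tag{20}$$
The first identity is obtained for smooth $u$ and extends by density. Thus $W_\kappa$ generates a smooth global flow $\Psi_\kappa(t)$ on $B$. This flow commutes with translations and conserves $\|u\|$ and every $\mathcal E_\varkappa$.

Differentiating the second identity in (20) in a direction $f\in\mathcal H$ gives $\langle\Gamma_\kappa'f,W_\varkappa\rangle=\langle W_\kappa,\Gamma_\varkappa'f\rangle$. By symmetry, $\Gamma_\kappa'W_\varkappa=\Gamma_\varkappa'W_\kappa$. Applying $\partial_x$ shows that the Lie bracket of $W_\kappa$ and $W_\varkappa$ vanishes, so their flows commute.

Define
$$(\Phi_\kappa(t)u)(x,y)=(\Psi_\kappa(t)u)(x+4\kappa^2t,y).$$
These are jointly continuous commuting groups with the same conserved quantities. Moreover,
$$\begin{aligned}
\partial_tP_RU&=P_RV_\kappa(U)&&\text{for }U=\Phi_\kappa(t)u,\\
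\partial_tP_RU&=P_R(V_\kappa-V_\varkappa)(U)&&\text{for }U=\Phi_\kappa(t)\Phi_\varkappa(-t)u.
\end{aligned} \tag{21}$$

### Equicontinuity

With $\alpha=(\theta+\xi)/2\kappa$ and $\gamma=(\theta-\xi)/2\kappa$, define the even symbol
$$a_\kappa=1-\operatorname{Re}(T^\top T)=\frac{\alpha^2+\alpha\gamma+\gamma^2+\alpha^2\gamma^2}{(1+\alpha^2)(1+\gamma^2)}.$$
This formula shows that
$$a_\kappa\sim\min(1,\lambda^2/\kappa^2),\qquad 4\kappa^2a_\kappa\to\lambda^2\ \text{ uniformly on each }\Omega_R. \tag{22}$$
By (6) and (13),
$$\frac{\mathcal E_\kappa(u)}{2\kappa^2}=\int a_\kappa|\hat u|^2\,d\zeta+\mathcal R_\kappa(u),\qquad |\mathcal R_\kappa(u)|\lesssim\kappa^{-1/2}\|u\|\,b_\kappa(u)^2\lesssim\kappa^{-1/2}A^3. \tag{23}$$

Call $Q\subset B$ *equicontinuous* if $\sup_{u\in Q}\|(1-P_R)u\|\to0$ as $R\to\infty$. Compact sets are equicontinuous. Let $Q^*$ be the set of $u\in B$ for which some $u_0\in Q$ satisfies $\mathcal E_\kappa(u)=\mathcal E_\kappa(u_0)$ for all $\kappa\ge\kappa_0$. This set contains $Q$ and is invariant under every $\Phi_\kappa$.

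**Lemma 6.** *If $Q$ is equicontinuous, then so is $Q^*$, and for every $R$,*
$$\lim_{\kappa\to\infty}\ \sup_{u\in Q^*}\|P_R(V_\kappa-V)(u)\|=0.$$

*Proof.* By (22) and (23), a subset of $B$ is equicontinuous if and only if $\kappa^{-2}\mathcal E_\kappa\to0$ uniformly on it. This proves the first claim.

For the second, write
$$V_\kappa(u)=\partial_x\Big(4\kappa^2a_\kappa u-8\kappa^4\operatorname{Re}\rho_\kappa^{[2]}-8\kappa^4\operatorname{Re}\rho_\kappa^{[\ge3]}\Big), \tag{24}$$
where $a_\kappa$ acts as a multiplier. After applying $P_R$, the linear term converges to the linear part of $P_RV$ by (22). The last term is $O_R(\kappa^{-1/2}A^3)$ by (12).

By equicontinuity, $Tu$ and $T^\top Tu$ tend to $u$ in $L^2$, uniformly on $Q^*$. So $(Tu)^2$ and $Tu\cdot T^\top Tu$ tend to $u^2$ in $L^1$, uniformly on $Q^*$. By (6), the Fourier transform of $8\kappa^4\rho_\kappa^{[2]}$ tends to $3\widehat{u^2}$ in $L^\infty(\Omega_R)$, again uniformly. Since $\Omega_R$ is bounded and symmetric, the claim follows. ∎

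### Proof of Theorem 1(a)

Let $Q$ be equicontinuous and $u\in Q$. We have
$$\Phi_\kappa(t)u-\Phi_\varkappa(t)u=\big(\Phi_\kappa(t)\Phi_\varkappa(-t)-\mathrm{id}\big)\Phi_\varkappa(t)u .$$
By (21) and the invariance of $Q^*$,
$$\|\Phi_\kappa(t)u-\Phi_\varkappa(t)u\|\le2\sup_{f\in Q^*}\|(1-P_R)f\|+|t|\sup_{f\in Q^*}\|P_R(V_\kappa-V_\varkappa)(f)\|.$$
Let $\kappa,\varkappa\to\infty$ and then $R\to\infty$. By Lemma 6,
$$\Phi(t)u:=\lim_{\kappa\to\infty}\Phi_\kappa(t)u$$
exists in $L^2$, uniformly for $u\in Q$ and bounded $t$. The limit does not depend on $A$, so $\Phi$ is defined on all of $\mathcal H$.

A convergent sequence together with its limit is equicontinuous, so $\Phi$ is jointly continuous. The group law passes to the limit by uniform convergence on $\{u\}^*$. The flow $\Phi$ conserves $\|u\|$ and every $\mathcal E_\kappa$, since these are continuous on $B$. Finally, Lemma 6 lets us pass to the limit in the integral form of the first line of (21). This gives (2). ∎

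## 6. Uniqueness

Let $\mathcal D=\partial_x(H^\infty\cap\mathcal H)$. For $u=\varphi_x$ with $\varphi\in H^\infty\cap\mathcal H$, we have
$$V(u)=-u_{xxx}+3\varphi_{yy}-6uu_x\in\mathcal H .$$
Fix $\kappa\ge\kappa_0$ and omit it from $\Gamma$, $W$ and $\Psi$. Let $\Psi'(\tau,u)$ be the derivative of $\Psi(\tau)$ at $u$.

**Lemma 7.** *Let $u\in\mathcal D\cap B$ and $\tau\in\mathbb R$.*

*(i) $\Psi(\tau)u\in\mathcal D$, and $\Psi'(\tau,u)V(u)=V(\Psi(\tau)u)$.*

*(ii) If $f\in\mathcal H\cap H^{1,0}$, then $\Psi'(\tau,u)f_x=\partial_xf(\tau)$ with $\|f(\tau)\|\le e^{C_\kappa|\tau|}\|f\|$.*

*Proof.* Write $u(\tau)=\Psi(\tau)u$. A function belongs to $H^\infty$ exactly when its translates depend smoothly, in $L^2$, on the translation parameter. The maps $\Psi$ and $\Gamma$ are smooth and commute with translations. Hence $u(\tau)$ and $\Gamma(u(\tau))$ are smooth curves in $H^\infty$. Also
$$u(\tau)=\partial_x\Big(\varphi+\int_0^\tau\Gamma(u(s))\,ds\Big)\in\mathcal D. \tag{25}$$

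For every $u\in\mathcal D\cap B$, we have $V_\varkappa(u)\to V(u)$ in $L^2$ as $\varkappa\to\infty$. To check this, use (24). The linear term converges by (22) and dominated convergence, because $\xi\lambda^2\hat u\in L^2$. The quadratic term converges by (6) and the algebra property of $\mathcal A$. The last term is $O(\varkappa^{-2})$ by (5).

By (20), $\langle\Gamma(u),V_\varkappa(u)\rangle=0$. Hence $\langle\Gamma(u),V(u)\rangle=0$ on $\mathcal D\cap B$. Differentiate this identity in the direction $\psi_x$, with $\psi\in H^\infty\cap\mathcal H$. By the symmetry of $\Gamma'$,
$$\langle\psi_x,\Gamma'(u)V(u)\rangle+\big\langle\Gamma(u),-\psi_{xxxx}+3\psi_{yy}-6(u\psi_x)_x\big\rangle=0 .$$
Therefore
$$W'(u)V(u)=-\Gamma_{xxxx}+3\Gamma_{yy}-6(u\Gamma_x)_x .$$
By (25), the right side evaluated at $u(\tau)$ is $\frac{d}{d\tau}V(u(\tau))$. So $V(u(\tau))$ solves the linearized equation $\dot z=W'(u(\tau))z$. This proves (i).

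For (ii), let $z(\tau)=\Psi'(\tau,u)f_x$ and $f(\tau)=f+\int_0^\tau\Gamma'(u(s))z(s)\,ds$. Then $z(\tau)=\partial_xf(\tau)$. For $\psi\in\mathcal H$, symmetry gives
$$|\langle\dot f(\tau),\psi\rangle|=|\langle f(\tau),W'(u(\tau))\psi\rangle|\le C_\kappa\|f(\tau)\|\,\|\psi\|.$$
Gronwall's inequality finishes the proof. ∎

### Proof of Theorem 1(b)

We may assume that $I$ is compact. Choose $A$ so that the compact set $Q=u(I)$ lies in $B$.

Let $\chi\in C_c^\infty(\mathbb R)$ be even, with $0\le\chi\le1$ and $\chi=1$ near $0$. Let $J_n$ be the multiplier
$$\chi(\xi/n)\,\chi(\eta/n)\,\big(1-\chi(n\xi)\big).$$
Each of these symbols is supported in some $\Omega_R$. The operators $J_n$ are uniformly bounded on $L^4$, and they converge strongly to the identity on $\mathcal H$ and on $\mathcal H\cap L^4$.

The curve $u_n=J_nu$ is $C^1$ and takes values in $\mathcal D\cap B$. By (2),
$$\partial_tu_n=V(u_n)+\partial_xf_n,$$
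where $f_n$ is the orthogonal projection of $3(u_n^2-J_n(u^2))$ onto $\mathcal H$. Since $u\in L^2(I;L^4)$, dominated convergence gives $f_n\to0$ in $L^1(I;L^2)$.

By the chain rule and Lemma 7, $U_n(t)=\Psi_\kappa(-t)u_n(t)$ satisfies
$$\partial_tU_n=(V-W_\kappa)(U_n)+\partial_x\tilde f_n,\qquad \|\tilde f_n(t)\|\le e^{C_\kappa|t|}\|f_n(t)\|.$$
Apply $P_R$, integrate in time, and let $n\to\infty$ with $\kappa$ fixed. Then translate by $-4\kappa^2t$. We find that $U(t)=\Phi_\kappa(-t)u(t)$ satisfies $\partial_tP_RU=P_R(V-V_\kappa)(U)$. Since $U(t)\in Q^*$,
$$\big\|P_R\big(\Phi_\kappa(-t)u(t)-u(0)\big)\big\|\le|t|\sup_{f\in Q^*}\|P_R(V-V_\kappa)(f)\|.$$
Let $\kappa\to\infty$ and use Lemma 6. As $R$ is arbitrary, $\Phi(-t)u(t)=u(0)$. ∎

## 7. Persistence of regularity

We now prove Theorem 1(c). Hölder's inequality on dyadic shells in $\lambda$ gives
$$\|\widehat{P_\kappa u}\|_{4/3}\lesssim\sum_{1\le R\le2\kappa,\ R\text{ dyadic}}R^{3/4-\sigma}\|u\|_{E^\sigma}.$$
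Hence
$$b_\kappa(u)\lesssim_\sigma\kappa^{-\min(\sigma,3/4)}\|u\|_{E^\sigma}\qquad(\sigma\ge0,\ \sigma\ne3/4). \tag{26}$$
The same sum shows that $\|u\|_4\lesssim\|\hat u\|_{4/3}\lesssim\|u\|_{E^\sigma}$ for $\sigma>3/4$.

**The case $0<s<1$.** We integrate the conservation laws in $\kappa$, as in [11, 13]. We treat the ranges $(j-1)/4\le s<j/4$ in turn for $j=1,2,3,4$. At each stage there is an exponent $\sigma\ge0$, already treated, with
$$s-\tfrac14<\sigma<\min(s,\tfrac34).$$
At the first stage we take $\sigma=0$. For $u\in E^\sigma\cap B$ put
$$\mathcal Q_s(u)=\|u\|^2+\int_{\kappa_0}^\infty\kappa^{2s-1}\int a_\kappa|\hat u|^2\,d\zeta\,d\kappa,\qquad \mathcal G_s(u)=\int_{\kappa_0}^\infty\kappa^{2s-1}\mathcal R_\kappa(u)\,d\kappa .$$

By (22), $\mathcal Q_s$ is the square of an equivalent Hilbert norm on $E^s$, with constants depending on $s$ and $A$. It is infinite outside $E^s$. By (23) and (26), the integrand of $\mathcal G_s$ is
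$$O\big(\kappa^{2s-2\sigma-3/2}A\|u\|_{E^\sigma}^2\big),$$
which is integrable. Thus $\mathcal G_s$ is bounded on $E^\sigma$-bounded subsets of $B$. By dominated convergence, it is also $L^2$-continuous on such sets.

The sum $\mathcal Q_s+\mathcal G_s$ is conserved by $\Phi$. The uniform bound in $E^\sigma$ therefore gives the uniform bound in $E^s$.

For continuity, let $u_n\to u$ in $E^s$ and $t_n\to t$. Then $\Phi(t_n)u_n\to\Phi(t)u$ in $L^2$ and weakly in $E^s$. Conservation and the continuity of $\mathcal G_s$ give $\mathcal Q_s(\Phi(t_n)u_n)\to\mathcal Q_s(\Phi(t)u)$. So the convergence is strong in $E^s$.

**The case $s=1$.** For $u\in E^{7/8}\cap B$, equations (6), (13) and (26) give
$$\mathcal E_\kappa(u)=\frac12\int4\kappa^2a_\kappa|\hat u|^2\,d\zeta-\operatorname{Re}\langle T^\top Tu,(Tu)^2\rangle+O\big(\kappa^{-1/2}A^2\|u\|_{E^{7/8}}^2\big).$$
Since $\hat u\in L^2\cap L^{4/3}$, both $Tu$ and $T^\top Tu$ tend to $u$ in $L^2\cap L^4$. So the pairing tends to $\int u^3$. By (22), the first term tends to $\frac12\int\lambda^2|\hat u|^2$. This follows from dominated convergence when the limit is finite, and from Fatou's lemma when it is infinite.

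Thus $\mathcal E_\kappa(u)\to\mathcal E(u)\in(-\infty,\infty]$ on $E^{7/8}\cap B$, and hence $\Phi$ conserves $\mathcal E$. The functional $\int u^3$ is bounded and $L^2$-continuous on bounded subsets of $E^{7/8}$. The preceding argument, applied to $\|u\|^2+2\mathcal E(u)$, gives the uniform bound and the continuity in $E^1$. This completes the proof of Theorem 1. ∎

## 8. Sharpness on the cylinder

We prove Theorem 2 by taking a high-frequency limit of periodic solitons of the type found in [21, 20].

Let $G(X,Y,T)=XT+X^4-3Y^2$. For a positive function $\tau(x,y,t)$, the function $u=2\partial_x^2\log\tau$ solves (1) if $\tau$ satisfies Hirota's bilinear equation $G(\mathbf D)\,\tau\cdot\tau=0$. On exponentials in $z=(x,y,t)$, the bilinear operator acts by
$$G(\mathbf D)\,e^{a\cdot z}\cdot e^{b\cdot z}=G(a-b)\,e^{(a+b)\cdot z}.$$

Let $\eta\to\infty$ through the frequencies of the circle. Define $N>0$, $m$, $\omega$ and $\varepsilon$ by
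$$m=1+N^2,\qquad \eta^2=m(m+1),\qquad \omega=4N^3+3N,\qquad \varepsilon=(m^2+1)^{-1/2},$$
and set
$$\tau=\cosh(x-7t)+\varepsilon\cos(Nx+\eta y+\omega t)>0 .$$
With $p=(1,0,-7)$ and $k=(N,\eta,\omega)$, direct substitution gives
$$G(p\pm ik)=0,\qquad G(2p)=-12,\qquad G(2ik)=12(m^2+1).$$
Since $G$ is even and $G(0)=0$,
$$G(\mathbf D)\,\tau\cdot\tau=\tfrac12G(2p)+\tfrac12\varepsilon^2G(2ik)=0.$$

So $u_N=2\partial_x^2\log\tau$ is a smooth solution that decays exponentially in $x$. By Theorem 1(b), $u_N(t)=\Phi(t)u_N(0)$. We have
$$u_N(t)=q(x-7t)+2\partial_x^2f_N,\qquad f_N=\log\big(1+\varepsilon\operatorname{sech}(x-7t)\cos(Nx+\eta y+\omega t)\big).$$
Since $\varepsilon\sim N^{-2}$, we have $\|f_N\|\lesssim N^{-2}$ and $\|f_N\|_{H^{2,0}}\lesssim1$, uniformly in $t$. Interpolation gives
$$\|u_N(t)-q(x-7t)\|_{H^{s,0}}\lesssim N^s\qquad(-2\le s\le0).$$
This proves the $L^2$ bound and the convergence for every $s<0$.

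On the other hand, the KdV soliton $q(x-4t)$ solves (1). By Theorem 1(b), it equals $\Phi(t)q$. ∎

## References

1. J. Bourgain, *Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I*, Geom. Funct. Anal. 3 (1993).
2. J. Bourgain, *On the Cauchy problem for the Kadomtsev–Petviashvili equation*, Geom. Funct. Anal. 3 (1993).
3. J. Colliander, C. Kenig, G. Staffilani, *On solutions for the Kadomtsev–Petviashvili I equation*, Mosc. Math. J. 1 (2001).
4. V. S. Dryuma, *Analytic solution of the two-dimensional Korteweg–de Vries equation*, JETP Lett. 19 (1974).
5. Z. Guo, *Remark on the low regularity well-posedness of the KP-I equation*, arXiv:2408.14932.
6. Z. Guo, L. Molinet, *On the well-posedness of the KP-I equation*, arXiv:2404.12364.
7. A. Ionescu, C. Kenig, *Local and global well-posedness of periodic KP-I equations*, Ann. of Math. Stud. 163 (2007).
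8. A. Ionescu, C. Kenig, D. Tataru, *Global well-posedness of the KP-I initial-value problem in the energy space*, Invent. Math. 173 (2008).
9. C. Kenig, *On the local and global well-posedness theory for the KP-I equation*, Ann. Inst. H. Poincaré Anal. Non Linéaire 21 (2004).
10. R. Killip, M. Vişan, *KdV is well-posed in $H^{-1}$*, Ann. of Math. 190 (2019).
11. R. Killip, M. Vişan, X. Zhang, *Low regularity conservation laws for integrable PDE*, Geom. Funct. Anal. 28 (2018).
12. S. Kinoshita, A. Sanwal, R. Schippa, *Improved well-posedness for quasilinear and sharp local well-posedness for semilinear KP-I equations*, arXiv:2408.16348.
13. H. Koch, D. Tataru, *Conserved energies for the cubic nonlinear Schrödinger equation in one dimension*, Duke Math. J. 167 (2018).
14. H. Koch, N. Tzvetkov, *On finite energy solutions of the KP-I equation*, Math. Z. 258 (2008).
15. R. Miura, C. Gardner, M. Kruskal, *Korteweg–de Vries equation and generalizations II*, J. Math. Phys. 9 (1968).
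16. L. Molinet, J.-C. Saut, N. Tzvetkov, *Well-posedness and ill-posedness results for the Kadomtsev–Petviashvili-I equation*, Duke Math. J. 115 (2002).
17. L. Molinet, J.-C. Saut, N. Tzvetkov, *Global well-posedness for the KP-I equation*, Math. Ann. 324 (2002).
18. W. Oevel, W. Schief, *Squared eigenfunctions of the (modified) KP hierarchy and scattering problems of Loewner type*, Rev. Math. Phys. 6 (1994).
19. T. Robert, *Global well-posedness of partially periodic KP-I equation in the energy space and application*, arXiv:1706.06903.
20. M. Tajiri, Y. Murakami, *Two-dimensional multisoliton solutions: periodic soliton solutions to the Kadomtsev–Petviashvili equation with positive dispersion*, J. Phys. Soc. Japan 58 (1989).
21. A. A. Zaitsev, *Formation of stationary nonlinear waves by superposition of solitons*, Sov. Phys. Dokl. 28 (1983).
22. V. E. Zakharov, E. I. Schulman, *Degenerative dispersion laws, motion invariants and kinetic equations*, Physica D 1 (1980).
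23. Y. Zhang, *Local well-posedness of KP-I initial value problem on torus in the Besov space*, Comm. Partial Differential Equations 41 (2016).
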